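\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\tl}{\triangleleft}

\begin{document}
\title[Braid Representations with Finite Image]
{Braid Representations with Finite Image Come from Weil Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F36; Secondary 20C15, 57K12}

\begin{abstract}
Let $n$ be large compared to $c$. We show that every representation of $B_n$ of degree at most $c^n$ which has finite image and is irreducible on pure braids occurs in a representation induced from a Weil representation. The inducing subgroup is, up to an abelian quotient, the stabilizer of a coloring by a bounded rack, and the symplectic module is a subquotient of a twisted Burau module with bounded fibers.
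\end{abstract}
\maketitle

\section{Introduction}

This paper determines the origin of the unitary representations $B_n\to U(d)$ with finite image, when $d\le c^n$ and $n$ is large compared to $c$. The first examples were found in Hecke algebras, where Jones \cite{J} obtained extensions of symmetric groups by $2$-groups and Birman and Wajnryb \cite{BW} obtained extensions of symplectic groups by $3$-groups. Goldschmidt and Jones \cite{GJ} constructed such representations by composing a Burau representation over a finite field with a Weil representation. A second source of examples is the Hurwitz action on tuples in a finite group, which underlies the finite images attached to twisted quantum doubles \cite{ERW}. Larsen and Rowell \cite{LR} asked for an explanation of the finite images in this range. They showed that a minimal non-solvable quotient is built from alternating groups or from classical groups of rank comparable to $n$. Later work, much of it around the Property F conjecture, treats representations known in advance to come from a braided fusion category \cite{GN,LiR,As} or a Yang--Baxter operator \cite{GR}.

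We assume no such structure and work with a single value of $n$. Theorem~\ref{t:main} says that the two sources, used one after the other, account for every finite image representation which is irreducible on the pure braid group $P_n$. One passes to the stabilizer of a coloring of the strands by a rack, takes a twisted Burau module for this stabilizer, forms a Weil representation, and induces. The rack and the twisting data are bounded in terms of $c$ alone. The result describes the representation itself, and not only the simple quotients of its image. One consequence, Theorem~\ref{t:order}, is that the projective order of the image of a braid generator is bounded in terms of $c$.

The hypothesis on $P_n$ expresses that the strands are indistinguishable. An irreducible representation which is not induced from a proper subgroup containing $P_n$ is, by Clifford theory, the tensor product of a projective representation of $S_n$ and a projective representation to which our theorem applies. The induced ones must be left out: by singling out three strands one makes any finite quotient of $B_3$ appear in degree $O(n^3)$. We do not decompose the induced Weil representations, and our constants are not effective.

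The proof has two main ingredients. Theorem~\ref{t:index} reconstructs a rack from a subgroup of exponential index. Theorem~\ref{t:linear} describes the representations of degree $O(n)$, over any field, of the commutator subgroup of the stabilizer of a coloring. The study of degree $O(n)$ over all fields was proposed for $B_n$ itself in \cite{LR}; see \cite{Fo,Sy} for complex representations of degree at most $n+1$.

Several ideas are borrowed. The cables of Lemma~\ref{l:path} come from the Conway--Parker theorem \cite{FV}. The link between braid invariance and de Finetti's theorem is due to Gohm and K\"ostler \cite{GK}. The monotonicity used in Section~\ref{s:linear} is a relative of \cite[Lemma 3.2]{LR}. Lemma~\ref{l:simple} follows the method of \cite{LS}, and much finer statements of its kind are in \cite{GLT}. The classification of finite simple groups is used from Section~\ref{s:exp} on.

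\section{Braid Groups}

In this section we collect the facts we need about the action of $B_n$ on colorings. We write $G'$ for the commutator subgroup of $G$.

A \emph{rack} is a set $Q$ with an operation $\tl$ for which each map $\pi_b\colon a\mapsto a\tl b$ is an automorphism. It is \emph{connected} if these maps generate a transitive group. For a tuple $y$ we write $a\tl y=(a\tl y_1)\tl y_2\cdots$. The group $B_n$ acts on the right on $Q^n$ by the \emph{Hurwitz moves}
$$(\ldots,a,b,\ldots)\sigma_i=(\ldots,b,a\tl b,\ldots).$$
Let $S(\kappa)$ be the stabilizer of $\kappa\in Q^n$, and $S[\kappa]$ that of its $\Aut(Q)$-orbit.

Let $\cF$ be the free rack on $x=(x_1,\ldots,x_n)$ and $F$ the free group on the $\pi_{x_i}$. The $n$ orbits of $F$ on $\cF$ are free, and we call them \emph{strands}. Each $g\in B_n$ defines an automorphism of $\cF$ taking $x$ to $x\cdot g$. A \emph{basis} is a tuple $x\cdot g$, a \emph{frame} is a subsequence of a basis, and an \emph{arc} is a frame of length one. Frames correspond to systems of disjoint arcs from a boundary point of a disk to its punctures (see \cite{FR}), and the following facts are standard.
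\begin{itemize}
\item Each frame $y$ begins a basis $(y,y')$. We call $y'$ a \emph{complement} of $y$.
\item A frame $y$ of length $k$ determines an embedding of $B_k$ in $B_n$. Its image $B(y)$ acts on $y$ by Hurwitz moves, and fixes every arc which precedes or follows all of $y$ in some frame.
\item The stabilizer of $y$ is $B(y')$. If $y_1\subset y$, then $B(y_1)\subset B(y)$.
\item If $(y,z)$ is a frame, then $y\tl z$ is a frame which determines the same embedding as $y$.
\end{itemize}
To \emph{slide} $z$ over a neighbor $y$ is to replace $(y,z)$ by $(z,y\tl z)$, or $(z,y)$ by $(y\tl^{-1}z,z)$. Reflecting the disk reverses frames and exchanges $\tl$ with $\tl^{-1}$, and we use this symmetry freely.

Make $\Z$ a rack by $a\tl b=a+1$. Let $W_k\subset B_k$ be the stabilizer of $0\in\Z^k$, and let $W(y)\subset B(y)$ be the corresponding subgroup. It is respected by the reflection. For any element $a$ of any rack, $s\mapsto a\pi_a^s$ is a homomorphism from $\Z$, so $W_k$ fixes every constant tuple.

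\begin{lemma}\label{l:W}
Let $I$ be a frame of length $m$.
\begin{enumerate}
\item If $m\ge5$ and $J\subset I$ consists of an entry $\alpha$ and three entries on one side of it, then $W(I\setminus\alpha)$ and $W(J)$ generate $W(I)$.
\item If $m\ge7$, then $W(I)=W(I)'W(J)$ for every $J\subset I$ of length $4$, and $W(I)'$ is transitive on subframes of any length $k\le m-4$.
\item If $m\ge12$, then $W(I)'$ is perfect.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $I=x$. Label $\cF$ by the homomorphism to $\Z$ sending each $x_i$ to $0$. For $k\ge3$, $B_k$ is transitive on $\Z^k$: the standard pure braid generators add the vectors $e_i+e_j$, and $\sigma_1$ changes the parity of the sum. Hence $W(I)$ is transitive on frames of length at most $m-3$ with given labels.

Consider the graph whose vertices are the arcs with a fixed label $t$ and whose edges are frames of length two. For a basis $z$, a unique even power of $\sigma_i$ gives the $i$th entry the label $t$; call the resulting arc $v_i(z)$. If $|i-j|\ge2$, then $v_i(z)$ is adjacent to $v_j(z)$, and $v_i(z\sigma_j)=v_i(z)$. As $m\ge5$, the graph is connected. So $W(I)$ is generated by the stabilizer of a vertex and any element moving that vertex to a neighbor. Suppose $\alpha$ is last in $J$, and let $y$ be the part of $I$ after $\alpha$. The stabilizer of $\alpha\tl y$ is $W(I\setminus\alpha)$. An element of $W(J)$ taking $\alpha$ to another entry $\beta$ of $J$ takes $\alpha\tl y$ to its neighbor $\beta\tl y$. This proves (1).

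Thus $W(I)$ is generated by the $W(J)$ with $|J|=4$. If $m\ge7$, these are conjugate to $W(C)$ for any frame $C$ of length $4$ with labels $0$, so $W(I)=W(C)W(I)'$. If $w\in W(I)$ carries $y_1$ to $y_2$, choose $C$ in a complement of $y_2$. Then $W(C)$ fixes $y_2$, and we may take $w\in W(I)'$.

For (3), work modulo $W(I)''$. The group $W(I)'$ is normally generated by $W(J)'$, where $J$ consists of the first eight entries. This commutes with $W(C)$, where $C$ consists of the last four, so by (2) it is central. A commutator therefore depends only on classes modulo $W(I)'$, and by (2) any two classes have commuting representatives.
\end{proof}

A \emph{coloring} consists of a finite transitive $F$-set $Q$, a set $T$ of strands, and an equivariant map $\kappa$ from the union of these strands to $Q$. A generating tuple in a finite connected rack gives a coloring of all the strands. A \emph{palette} is a frame having exactly $40$ entries of each color and no others. A basis is \emph{$s$-rich} if it contains $s$ palettes, each wholly preceding the next.

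\begin{lemma}\label{l:path}
There is $t(s)\ge\max(s,50)$, depending only on $s$ and $|Q|$, with the following properties. If $|T|\ge t(s)$, there is an $s$-rich basis. Any two $t(s)$-rich bases are joined by Hurwitz moves through $s$-rich bases.
\end{lemma}

\begin{proof}
The \emph{value} of an arc $z$ consists of its color, if any, and the permutation of $Q$ induced by $\pi_z$. Put $M=40\,|Q|!$. A \emph{cable} is a run of $M$ consecutive colored entries with the same value. Sliding a cable over an entry does not change the value of that entry. Sliding $z$ over a cable changes the color of the cable by $\pi_z^{\pm1}$.

Put $k=(s+1)|Q|$, and choose $w$ so that among any $w$ colored entries some $kM+1$ have the same value. A \emph{window} is an interval of positions containing exactly $w$ colored entries. Given a basis $z$ and a window $X$, there is a braid $u$ supported in $X$ such that $z\cdot u$ has in $X$ a run of $k$ cables and one spare entry, all with the same value. Among the braids which treat each of these cables as one strand and return it to its place, let $\Pi_X$ be the normal subgroup of those which become trivial when the cables are erased. It is generated by braids in which one cable travels round one other entry or cable. So its elements change only the values of the cables. They can be carried out by moves during which at most one other entry at a time has the wrong value.

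Because of the spare entry, the entries outside the cables generate a group transitive on $Q$. Hence some $p\in\Pi_X$ gives the cables colors running $s+1$ times through $Q$. Call $z\cdot up$ a \emph{repair} of $z$ at $X$. This proves the first assertion.

Take $t(s)\ge5w+s+1$, and call two bases \emph{linked} if they are joined through $s$-rich bases. A $t(s)$-rich basis is linked to all its repairs. It therefore suffices to link a given repair $z\cdot up$ at $X$ to some repair of $z\sigma$, where $\sigma=\sigma_i^{\pm1}$. Choose a window $Y$ disjoint from $X$ and from $\{i,i+1\}$. Choose a repair $z\cdot uvp'$ of $z\cdot u$ at $Y$ in which $p'$ treats each cable of $X$ as one strand; the spare entry of $X$ makes this possible. Now $v$ and $p'$ normalize $\Pi_X$, while $u$ and $\sigma$ normalize $\Pi_Y$ and commute with $v$. Thus
$$upvp'=uvp'p_1,\qquad uvp'u^{-1}\sigma=\sigma vp_2,$$
with $p_1\in\Pi_X$ and $p_2\in\Pi_Y$. Starting from $z\cdot up$, carry out $v$, $p'$, $p_1^{-1}$, $u^{-1}$, $\sigma$ in turn. The cables of $X$ supply $s$ palettes during the first two steps, and those of $Y$ do so during the last three. We arrive at a repair of $z\sigma$.
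\end{proof}

We call a basis \emph{very rich} if it is $t(7)$-rich.

\begin{prop}\label{p:stab}
Let $Q$ be a finite connected rack and $K$ a sufficiently large integer. Let $n\ge K$, and let $\kappa\in Q^n$ generate $Q$. Put $S=S(\kappa)$ and $S(y)=S\cap B(y)$. Call a frame \emph{regular} if it has a complement of length at least $K$ whose colors generate $Q$.
\begin{enumerate}
\item Every tuple of length at most $n-K$ is the color of a regular frame.
\item $S'$ is transitive on the regular frames with given colors.
\item $S'$ is generated by the groups $W(I)'$, where $I$ is a monochromatic subframe of length $40$ of a very rich basis. In particular $S'$ is perfect.
\item The stabilizer in $S'$ of a regular frame with complement $y'$ is $S(y')'$.
\item If $(\alpha,\beta)$ is a regular frame, the stabilizers of $\alpha$ and $\beta$ in $S'$ generate $S'$.
\end{enumerate}
\end{prop}

\begin{proof}
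In a $2$-rich basis, slide an entry of any desired color from the first palette to the front. The remaining colors still generate, and (1) follows by induction. Similarly, a subframe of length $k\le n-K$ of a $(k+1)$-rich basis is regular, since sliding it to the front turns one of the palettes into a palette.

Let $S_0\subset S'$ be the normal subgroup of $S$ generated by the groups in (3). Extend two regular arcs of color $q$ to $t(t(7))$-rich bases, and join these through very rich bases. In each of them the entries of color $q$ lie in one $S_0$-orbit, by Lemma~\ref{l:W}, and consecutive bases share such an entry. So $S_0$ is transitive on regular arcs of color $q$. Applying this to complements, we obtain (2) for $S_0$ by induction on the length. Consequently $S=S_0S(y')$ whenever $y'$ is a complement of a regular frame. If $n\ge2K$, choose a basis whose first $K$ colors and last $K$ colors both generate. By symmetry, $S/S_0$ is the image of each of two commuting subgroups, so it is abelian. After enlarging $K$, this gives (2) and (3).

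We have seen that $S(y')^{\mathrm{ab}}\to S^{\mathrm{ab}}$ is onto, and (4) says that it is injective. By (1), if $a$ and $b$ are long generating tuples and $b$ is much longer than $a$, then $S(b)^{\mathrm{ab}}$ is a quotient of $S(a)^{\mathrm{ab}}$. If injectivity failed for arbitrarily long $y'$, we would get an infinite chain of proper quotients of a finitely generated abelian group. So (4) holds for large $K$.

For (5), form the bipartite graph whose edges are the regular frames with the colors of $(\alpha,\beta)$. The edges occurring in one $7$-rich basis form a connected subgraph, and consecutive $7$-rich bases share an edge. The graph is thus connected by Lemma~\ref{l:path}, and $S'$ is transitive on its edges.
\end{proof}

\section{Subgroups of Exponentially Bounded Index}

In this section we recover a rack from a subgroup. We call a subgroup of $B_n$ \emph{full} if its image in $S_n$ contains $A_n$.

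\begin{thm}\label{t:index}
Let $n$ be sufficiently large in terms of $c$, and let $H\subset B_n$ be a full subgroup of index at most $c^n$. Then there are a connected rack $Q$ with $|Q|\le c$ and a generating tuple $\kappa\in Q^n$ such that
$$S(\kappa)'\subset H\subset S[\kappa].$$
\end{thm}

Suppose we have counterexamples with $n\to\infty$. We take limits along a non-principal ultrafilter, and assertions are meant for almost all $n$. \emph{Bounded} means independent of $n$. The \emph{density} of a frame $I$ is $\lim|I|/n$, and $I$ is \emph{large} if its density is positive.

\begin{defn}
A frame $I$ is \emph{homogeneous} if $|I|\ge40$ and $W(I)'\subset H$.
\end{defn}

This property passes to $H$-translates and to subframes of length at least $40$. If $(I,z)$ is a frame, it holds for $I$ if and only if it holds for $I\tl z$.

\begin{lemma}\label{l:union}
If two homogeneous subframes $I$, $J$ of a frame meet, their union is homogeneous.
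\end{lemma}

\begin{proof}
Suppose first only that $W(I)',W(J)'\subset H$ and $|I\cap J|\ge7$. We show that $W(I\cup J)'\subset H$, and may assume $|J\setminus I|=1$. By Lemma~\ref{l:W}(2), both $W(I)$ and $W(J)$ preserve the $W(I\cap J)$-orbit of the trivial coset of $H$, and act on it through the abelian image of $W(I\cap J)$. They generate $W(I\cup J)$, which proves this case.

Otherwise, take $\alpha\in I\cap J$. Choose $I_0\subset I\setminus J$ and $J_0\subset J\setminus I$ of length $7$, each on one side of $\alpha$, with one wholly preceding the other. One of them, say $J_0$, lies outside the interval spanned by $\alpha$ and the other. For each $\beta\in I_0$, an element of $W(\alpha\cup I_0)'\subset H$ takes $\alpha$ to $\beta$ and fixes $J_0$. Hence $W(\beta\cup J_0)'\subset H$. The first case now applies successively to $I_0\cup J_0$, $I\cup J_0$ and $I\cup J$.
\end{proof}

The maximal homogeneous subframes of a frame are therefore disjoint. We call them its \emph{classes}.

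We use the theorem of de Finetti and Ryll-Nardzewski \cite[Theorem 1.1]{Ka}: if all subsequences of an infinite random sequence have the same law, then its terms are independent and identically distributed given the tail $\sigma$-algebra. Let $\omega$ be a uniformly random point of $H\backslash B_n$. It represents a random basis modulo $H$, and all subframes of this basis of a given length have the same law.

\begin{prop}\label{p:exist}
There is a large homogeneous frame.
\end{prop}

\begin{proof}
Renumber the positions so that $0$ is near the middle. Let $R_k$ and $L_k$ be generated by the $\sigma_i$ with $i>k$ and $i<-k$ respectively. We identify sets of positions with subframes of $x$. We claim that there is a bounded $J$ such that, for every sufficiently large bounded $k$, with probability at least $0.9$, two thirds of $(-k,k]$ is covered by $J$ sets $I$ for which $W(I)$ fixes the orbit $\omega R_k$.

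Grant this. By symmetry the same holds for $L_k$. So, for large $k$, with probability at least $0.8$ there is $I\subset(-k,k]$ of size $40$ for which $W(I)$ fixes both orbits. For $\omega'\in\omega W(I)$ and $b_1,b_2\in W(I)$, write $\omega'b_1=\omega'l$ and $\omega'b_2=\omega'r$, with $l\in L_k$ and $r\in R_k$. Then $\omega'b_1b_2=\omega'lr=\omega'b_2b_1$, so $W(I)'$ fixes $\omega$. Hence a given subframe of length $40$ of the random basis is homogeneous with probability bounded below. In some basis a positive proportion of these subframes are homogeneous, and this basis has a large class.

To prove the claim, we first bound orbits. Let $B^*$ be the braid group of the last $\lfloor n/5\rfloor$ positions. Let $\Gamma_0$ be the braid group of $\ell$ consecutive positions near $0$, and let $\Gamma_1,\ldots,\Gamma_t\subset B^*$ be as many groups of this kind as fit on disjoint intervals. Let $e_j$ be the expected logarithm of the size of the $\Gamma_0$-orbit of the set $\omega\Gamma_1\cdots\Gamma_j$. The $e_j$ are non-increasing. As the $\Gamma_i$ commute and can be permuted by conjugation,
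$$e_0+\cdots+e_t=\mathbb E\log|\omega\Gamma_0\cdots\Gamma_t|\le n\log c.$$
So the expected logarithm of the size of the $\Gamma_0$-orbit of $\omega B^*$ is at most $6\ell\log c$.

Next we pass to a limit. For each $k\ge0$, let $\varphi_k$ assign independent uniform labels in $[0,1]$ to the $R_k$-orbits. Let $s$ be the product, in order, of the $\sigma_i$ with $|i|<n/4$. It commutes with $B^*$, and conjugation by it shifts bounded indices by one. Consider the array $(\varphi_k(\omega g))_{k,g}$, where $g$ runs over the free group on $\sigma_0$ and $s$. Its laws converge to an invariant measure on a compact metrizable space. On the support of this measure act the braid group on $\{\sigma_i\}_{i\in\Z}$ and a shift. The array is unchanged when $\omega$ is moved by $B^*$. So, by lower semicontinuity, the limit array $\xi$ satisfies
$$f(\ell):=\mathbb E\log|\xi B_\ell|\le6\ell\log c.$$
For a braid $b$ on $(-k,k]$, the labels $\varphi_k(\omega b)$ and $\varphi_k(\omega)$ are equal if $b$ fixes $\omega R_k$, and independent otherwise. The index of the stabilizer of $\omega R_k$ is tight, and there are finitely many subgroups of each index. So the law of this stabilizer converges to that of $\{b:\varphi_k(\xi b)=\varphi_k(\xi)\}$, and we may prove the claim for the latter.

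Let $\cA_k$ be the $\sigma$-algebra of sets invariant under all $\sigma_i$ with $i>k$. Thus $\varphi_k$ is $\cA_k$-measurable. Let $\cO_{i,j}$ consist of the sets invariant under the braid group of $[i,j]$. For a finite $\cA_1$-measurable partition $\mathcal P$, the conditional entropies satisfy
$$\Ent(\mathcal P\mid\cO_{1,\ell})\le\Ent(\cO_{2,\ell}\mid\cO_{1,\ell})=f(\ell)-f(\ell-1).$$
Since $\cO_{1,\ell}$ decreases to $\cA_0$, the number $\delta=\Ent(\cA_1\mid\cA_0)$ is finite. The shift gives $\Ent(\cA_r\mid\cA_0)=r\delta$.

For $i\ge1$, let $X_i(\xi)$ be the $\cA_1$-atom of $\xi\sigma_{i-1}\cdots\sigma_1$. By the braid relations, $X_i$ is invariant under $\sigma_j$ for $j\ge1$, $j\ne i-1,i$, and $X_i(\xi\sigma_i)=X_{i+1}(\xi)$. So all subsequences of $(X_i)$ have the same law. The tail $\sigma$-algebra contains $\cA_0$ and is invariant, so it equals $\cA_0$. Hence $\Ent(X_1,\ldots,X_r\mid\cA_0)=r\delta$, and $X_1,\ldots,X_r$ generate $\cA_r$.

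On almost every fiber over $\cA_0$, the $X_i$ are therefore independent samples from a countable set $Q$, and the atoms of $\cA_r$ are the points of $Q^r$. The braid $\sigma_1$ permutes $Q^2$ by a rule $(a,b)\mapsto(b,a\tl b)$. Sliding the positions $i,i+1$ to the front shows that $\sigma_i$ acts by the same rule. By the braid relation, $Q$ is a rack. So $W(I)$ fixes the $\cA_r$-atom whenever $X_i$ is constant on $I\subset[1,r]$. By the law of large numbers there is $J$ such that, for large $r$, with probability greater than $0.9$, some $J$ values occupy two thirds of $[1,r]$. Shifting $[1,2k]$ to $(-k,k]$ proves the claim.
\end{proof}

\begin{lemma}\label{l:entropy}
For each $\epsilon>0$ there is $J$ such that, for every sufficiently large bounded $L$, no frame of density at least $\epsilon$ is a concatenation of segments each made of $J$ homogeneous blocks of length $L$ in distinct classes.
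\end{lemma}

\begin{proof}
Suppose there are $t$ segments. Let $O_i$ be the orbit of the trivial coset under the braid group of the frame left by deleting the first $i$ segments. For some $i\le t/2$ we have $|O_{i+1}|\ge c^{-3JL/\epsilon}|O_i|$. A random point of $O_i$ represents a random frame of unbounded length. With probability at least $c^{-3JL/\epsilon}$, its first $JL$ entries form $J$ consecutive classes of length $L$.

The law of the family of homogeneous subsets of $k$ positions depends only on $k$. In the limit we obtain a random family of finite subsets of $\Q$ whose law is invariant under increasing bijections. By Lemma~\ref{l:union} it defines a partition of $\Q$, with singletons for the points not covered. Mark the parts with independent uniform labels. By de Finetti's theorem the marks of the positive integers are exchangeable, and hence so is their partition. Therefore
$$c^{-3JL/\epsilon}\le\frac{J!\,(L!)^J}{(JL)!}.$$
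This is false if $J>c^{3/\epsilon}$ and $L$ is large.
\end{proof}

A \emph{configuration} is a frame which is a concatenation of boundedly many large homogeneous blocks.

\begin{lemma}\label{l:sort}
Given a configuration, there are arbitrarily large bounded $M$ with the following property. Let $q_1,q_2,\ldots$ be a sequence of its classes in which each class $q$ occurs at most $|q|/M-O(1)$ times. Then there is a frame made of homogeneous blocks of length $M$ whose $i$th and $j$th blocks are in the same class if and only if $q_i=q_j$.
\end{lemma}

\begin{proof}
Let $I$ precede $I'$ among the given blocks. Cut from $I$ consecutive pieces $I_1,\ldots,I_t$ of large bounded length $L$, where $t\le|I'|$ is proportional to $n$. Let $Y_s$ consist of the last $s$ entries of $I'$. Then $(I_1\tl Y_1,\ldots,I_t\tl Y_t)$ is a frame. By Lemma~\ref{l:entropy}, two of its blocks, with indices $s$ and $s+d$ and with $d$ bounded, are in the same class. Cancelling $Y_s$, we find that $(I_s,I_{s+d}\tl P)$ is homogeneous for some $P\subset I'$ of length $d$. Apply Lemma~\ref{l:W}(2) to $I$ and to $I'$. It shows that $(A,A'\tl P)$ is homogeneous whenever $A$ precedes $A'$ in $I$, both of length $L$, and $P\subset I'$ has length $d$.

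Suppose $(A,A',w,P)$ is a frame and $(A,A',w)$ is homogeneous. Lemma~\ref{l:union}, applied in $(A,A'\tl P,w\tl P)$, shows that $(A,w\tl P)$ is homogeneous. So $w$ stays in the class of $A$ when $P$ slides over it.

Let $M$ be a multiple of all the numbers $d$ and at least twice each $L$. Trim the given blocks to multiples of $M$, and leave the first $M$ entries of each in place. Repeatedly take the last $M$ entries of a block and slide over them what remains of the later blocks. This builds the required frame from right to left.
\end{proof}

Now suppose a coloring is given. A frame containing a palette is \emph{compatible} if its entries of each color are homogeneous and distinct colors lie in distinct classes. We use two facts repeatedly. The union of two compatible subframes sharing a palette is compatible. If $(y,z)$ is a frame, then $y$ is compatible if and only if $y\tl z$ is.

An entry $z$ of a frame is \emph{correct} if every frame obtained by sliding $z$ over zero or more entries and then deleting it is compatible. It \emph{passes a test} if there is a subframe $(R,R',z)$, with $R$ and $R'$ palettes, such that $(R,R'\tl z)$ is compatible, or if the mirror image of this holds. A basis is \emph{good} if it is $7$-rich and compatible and all its entries are correct.

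\begin{lemma}\label{l:test}
If a frame is compatible after deleting $z$, and $z$ passes a test, then $z$ is correct.
\end{lemma}

\begin{proof}
Write the frame as $(y,z,y')$ with $R,R'\subset y$. Put $u=(y,y'\tl^{-1}z)$ and $\Phi_p=(u_{\le p},u_{>p}\tl z)$. We must show that every $\Phi_p$ is compatible. Fix $p$ between $R$ and $R'$. Then $\Phi_p$ is the union of $(y_{\le p},y')$, $(R,R'\tl z)$ and $y_{>p}\tl z$, so it is compatible. Hence $u_{>p}$ is compatible, and as it shares $R'$ with $y$, so is $u$. For $p'\le p$, the frame $\Phi_{p'}$ is the union of $(u_{\le p'},R'\tl z)\subset\Phi_p$ and $u_{>p'}\tl z$. For $p'\ge p$, it is the union of $(R,u_{>p'}\tl z)\subset\Phi_p$ and $u_{\le p'}$.
\end{proof}

\begin{lemma}\label{l:good}
If one very rich basis is good, then all are.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:path}, it suffices to consider one move from a good basis to a $7$-rich basis. The move slides a correct entry, so the new basis is compatible. At least five of the old palettes lie wholly to one side or the other of the two positions involved. Each unchanged entry passes a test with two of these, so it is still correct.

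For the new entry, we may assume that palettes $R_1,R_2,R_3$ precede the move, which exchanges $(y,z)$ and $(z,y')$ with $y'=y\tl z$. Here $z$ is correct, as is one of $y,y'$ in its own basis. It suffices to show that each of $y,y'$ passes a test if and only if the frame
$$E=(R_1,\ (R_3\tl y)\tl z)=(R_1,\ (R_3\tl z)\tl y')$$
is compatible.

If $y$ passes, then $(R_1,R_2,R_3\tl y)$ is compatible, and Lemma~\ref{l:test}, applied to $z$ in $(R_1,R_2,R_3\tl y,z)$, shows that $E$ is compatible. If $E$ is compatible, then so is $(R_1,R_2\tl z,(R_3\tl y)\tl z)$, and hence so is $(R_2,R_3\tl y)$. For $y'$, apply Lemma~\ref{l:test} in $(R_1,R_2,R_3\tl z,y')$, where compatibility of $E$ is itself a test.
\end{proof}

\begin{prop}\label{p:color}
There is a coloring, with $Q$ bounded and $|T|/n$ bounded below, which has a very rich good basis.
\end{prop}

\begin{proof}
By Proposition~\ref{p:exist} there is a configuration, of density $\tau>0$, say. For any configuration of density $\tau$, let $\mu$ be the vector of densities of its classes. Take $J$ from Lemma~\ref{l:entropy} with $\epsilon=\tau/2$. Some $\mu_q$ is at least $\tau/J$, since otherwise Lemma~\ref{l:sort} would let us form segments of $J$ blocks from distinct classes out of almost all the entries. Put $\gamma=\tau/(2J(2J+1))$. At most $2J$ of the $\mu_q$ are at least $\tau/2J$, so there is $\theta\in(\tau/2J,\tau/J]$ such that no $\mu_q$ lies in $[\theta-\gamma,\theta)$. Call $q$ \emph{heavy} if $\mu_q\ge\theta$.

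Choose $\eta$ small and $s\in4\Z$ large in terms of $\tau$ and $J$. Choose a configuration of density $\tau$ with $\|\mu\|^2=\sum\mu_q^2$ within $\eta$ of the infimum. By Lemma~\ref{l:sort}, we may suppose that it consists of $s$ segments, each containing a block of density $\mu_q/s$ from each class $q$. Append a complement, and let $z$ be any entry of the resulting basis. At least $s/2-1$ whole segments lie on one side of $z$. Slide $z$ over the nearest $s/4$ of these and whatever lies between. Deleting $z$, the complement, and pieces of density zero, we obtain a configuration of density $\tau$.

The entries which were passed over fall into classes as before, and so do the others. Each class $q$ of the first kind either merges with a class $\pi(q)$ of the second kind or forms a new class $\pi(q)$, and $\pi$ is injective. The new vector of densities is within $O(1/s)$ of $\frac34\mu+\frac14\pi_*\mu$, and
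$$\|\tfrac34\mu+\tfrac14\pi_*\mu\|^2=\|\mu\|^2-\tfrac3{16}\|\mu-\pi_*\mu\|^2.$$
Thus $\|\mu-\pi_*\mu\|<\gamma$, and $\pi$ permutes the heavy classes.

Let $\pi_z$ act on the heavy classes by $\pi$ or $\pi^{-1}$, according as $z$ was slid to the left or right. This defines an action of $F$. Let $Q$ be an orbit, and color each entry of a class in $Q$ by that class. The basis is very rich and compatible, and every entry passes a test.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:index}]
Among colorings as in Proposition~\ref{p:color} with a given $|Q|$, choose $\kappa$ with $|T|$ maximal. Let $h\in H$ satisfy $|T\cap hT|\ge|T|-1$. The coloring $\kappa'=\kappa\circ h^{-1}$ of $hT$, with the transported action of $F$, also has a very rich good basis. The pair $(\kappa,\kappa')$ colors a positive proportion of the strands with values in a single $F$-orbit $Q''\subset Q\times Q$. Choose a very rich basis for this coloring. It is very rich, hence good, for both $\kappa$ and $\kappa'$.

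Two of its entries in $T\cap hT$ have the same $\kappa$-color if and only if they are in the same class, and likewise for $\kappa'$. So $Q''$ is the graph of an isomorphism of $F$-sets, under which $\kappa$ and $\kappa'$ agree on $T\cap hT$. Together they color $T\cup hT$, and the basis is good for this coloring by Lemma~\ref{l:test}. By maximality, $hT=T$. Since $H$ is full, $T$ must contain all the strands. It follows that every $h\in H$ preserves $\kappa$, and the action of $F$, up to a permutation of $Q$.

In a very rich basis, let $y,z$ lie among $40$ consecutive entries of one color. Some $h\in H$ in the braid group of these entries takes $y$ to $z$. It fixes a palette, so its permutation of $Q$ is trivial, and $\pi_y$ and $\pi_z$ act alike. Hence the permutation attached to an entry depends only on its color. In a sufficiently rich basis, take $y,z$ of any two colors from the first two palettes, and braid these palettes so that $y\tl z$ becomes an entry. We find that $q\tl q'=q\pi_{q'}$ makes $Q$ a connected rack and $\kappa$ a homomorphism. Thus $H\subset S[\kappa]$.

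Lemma~\ref{l:good} and Proposition~\ref{p:stab}(3) give $S(\kappa)'\subset H$. Finally, Proposition~\ref{p:stab}(1) gives $|Q|^{n-K}\le c^n|\Aut(Q)|$, so $|Q|\le c$.
\end{proof}

\section{Representations of Linearly Bounded Degree}\label{s:linear}

In this section we fix a finite connected rack $Q$ and a generating tuple $\kappa\in Q^n$, and use the notation of Proposition~\ref{p:stab}.

A \emph{$Q$-module} \cite{AG} is a rack $A$ with a homomorphism $A\to Q$ whose fibers $A_q$ are abelian groups, such that $\tl\colon A_a\times A_b\to A_{a\tl b}$ is additive. It is a module over a field if the fibers are vector spaces and these maps are linear. The group $S$ acts by Hurwitz moves on the \emph{twisted Burau module}
$$A^\kappa=A_{\kappa_1}\times\cdots\times A_{\kappa_n},$$
which is also the set of lifts of $\kappa\colon\cF\to Q$ to $A$. When $Q$ is a point and $u\tl v=tu+(1-t)v$, this is the Burau representation.

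\begin{lemma}\label{l:small}
Let $V$ be a finite-dimensional $S'$-module over a field, and $I$ a regular monochromatic frame of length $40$. Let $r$ be the total dimension of the non-trivial composition factors of $W(I)'$ on $V$. If $r>0$, then
$$\lfloor(n-K)/40\rfloor\,r\le\dim V\cdot\log_2r.$$
In particular, for large $n$, every non-trivial $S'$-module has dimension at least $n/50$.
\end{lemma}

\begin{proof}
We may assume that the field is algebraically closed. By Proposition~\ref{p:stab}, the perfect group $W(I)'$ has $\lfloor(n-K)/40\rfloor$ commuting conjugates in $S'$. A composition factor for their product on which $j\ge1$ of them act non-trivially has dimension between $2^j$ and $r$. Summing $j$ times the dimension over all factors gives the inequality. If $r=0$ for all $I$, then each $W(I)'$ acts unipotently, hence trivially, and so does $S'$.
\end{proof}

\begin{thm}\label{t:linear}
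Let $n$ be sufficiently large in terms of $Q$ and $C$. Let $V$ be an $S(\kappa)'$-module of dimension at most $Cn$ over any field, with no non-zero trivial submodule or quotient. Then $V$ is a subquotient of $A^\kappa$ for some $Q$-module $A$ over that field with fibers of dimension at most $C$.
\end{thm}

\begin{proof}
Replacing $V$ by its dual, we may show instead that $V$ is a subquotient of $(A^\kappa)^*$. We again consider a sequence of counterexamples and use an ultrafilter.

For a regular frame $y$, let $V(y)$ be the subspace fixed by the stabilizer of $y$ in $S'$. It increases with $y$ and is unchanged by Hurwitz moves on $y$. By Proposition~\ref{p:stab}(2), the spaces attached to frames with the same colors are canonically isomorphic. For subframes of a regular frame,
\begin{equation}\label{e:cap}
V(y_1)\cap V(y_2)=V(y_1\cap y_2).
\end{equation}
Indeed, by induction it is enough to treat $y_1=y\cup\alpha$ and $y_2=y\cup\beta$. In this case, slide $y$ to the front and apply Proposition~\ref{p:stab}(4) and (5) to its complement. Note that $V(\emptyset)=0$.

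Let $I$ be as in Lemma~\ref{l:small}, with complement $I'$, and put $\Gamma=W(I)'$. We claim that
\begin{equation}\label{e:local}
[V,\Gamma]\subset V(I).
\end{equation}
As $\Gamma$ is perfect, the $\Gamma$-module $[V,\Gamma]$ has no trivial quotient. Its largest semisimple quotient thus has dimension at most $r$, which is bounded by the lemma. The group $S(I')'$ commutes with $\Gamma$, and by the lemma it acts trivially on this quotient. It therefore acts unipotently on $[V,\Gamma]$, and being perfect, it acts trivially. Proposition~\ref{p:stab}(4) gives the claim.

Put $\delta(y,\alpha)=\dim V(y\cup\alpha)/V(y)$. By (\ref{e:cap}), this is non-decreasing in $y$. Sliding the later entries of $y$ over $\alpha$, we can always arrange that $\alpha$ comes last. If $y$ has bounded length, we can append $n-O(1)$ further entries with the color of $\alpha$, so $\delta(y,\alpha)\le C$. Let $\delta$ be the largest value taken for bounded $y$, attained by the colors $(a,q_0)$. Choose a tuple $w$ such that every element of $Q$ is $q_0\tl w'$ for some terminal segment $w'$ of $w$. From now on $P$ denotes a frame with colors $(a,w)$. By sliding, any regular frame $P\cup\alpha$ can be changed, without changing $P$, to one in which $\alpha$ has color $q_0$ and follows the initial part $a$. So $\delta(P,\alpha)=\delta$ for all $\alpha$. With (\ref{e:cap}) and the maximality of $\delta$, this gives
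\begin{equation}\label{e:sum}
V(P\cup y)/V(P)=\bigoplus_{\alpha\in y}V(P\cup\alpha)/V(P)
\end{equation}
for all regular frames $P\cup y$ of bounded length.

Let $A_q$ be the dual of $V(\alpha,P)/V(P)$, where $\alpha$ has color $q$. By (\ref{e:sum}), a functional on $V(y,P)/V(P)$ is a tuple in $A=\coprod A_q$ lying over the colors of $y$. A Hurwitz move on $y$ does not change this space. It changes the tuple by an invertible linear rule $(u,v)\mapsto(v,u\tl v)$ which depends only on the two colors involved. The braid relation shows that $A$ is a $Q$-module.

For $\varphi\in A^\kappa$ and bounded regular $y$, the tuple $\varphi(y)$ defines a functional on $V(y)$. We obtain a map
$$\iota_y\colon V(y)\to(A^\kappa)^*.$$
It is independent of $P$, by Proposition~\ref{p:stab}(2), and injective, by (\ref{e:cap}). These maps are $S'$-equivariant and compatible with Hurwitz moves and with passage to subframes. Let $G_y\subset V\oplus(A^\kappa)^*$ be the graph of $\iota_y$. Put $\ell=\max(|P|+1,40)$, and let $N$ be the submodule spanned by the $G_y$ with $|y|\le\ell$. By (\ref{e:local}) and Proposition~\ref{p:stab}(3), $N$ projects onto $[V,S']=V$. It remains to show that $N\cap V=0$.

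Fix a large bounded $s$. For an $s$-rich basis $z$, let $N_z$ be spanned by the $G_y$ with $y\subset z$ and $|y|\le\ell$. If $y\subset z$ has length $\ell+1$, then $z$ contains a frame $P$ disjoint from $y$, and (\ref{e:sum}) shows that $G_y\subset N_z$. Hence $N_z$ is unchanged by a move between $s$-rich bases. By Lemma~\ref{l:path}, $N=N_z$ for every $t(s)$-rich basis $z$.

Given $I$ as above, choose such a basis containing $I$. For $g\in W(I)'$ and $y\subset z$ of length at most $\ell$, the space $G_{y\cup I}$ is $g$-invariant, so $(g-1)G_y\subset G_I$ by (\ref{e:local}). Thus $(g-1)N\subset G_I$. If $(v,0)\in N$, the injectivity of $\iota_I$ gives $gv=v$. These elements $g$ generate $S'$, so $v=0$.
\end{proof}

\section{Representations of Exponentially Bounded Degree}\label{s:exp}

In this section implied constants depend only on $c$, and $n$ is large in terms of $c$.

\begin{defn}
A linear or projective representation on a complex vector space $E$ is a \emph{Weil representation} if it normalizes a finite abelian subgroup $V\subset\PGL(E)$ of squarefree exponent which acts irreducibly. We call $V$ its \emph{phase space}.
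\end{defn}

Commutators define an invariant non-degenerate alternating pairing on $V$. We have $|V|=(\dim E)^2$, and $V$ is its own centralizer in $\PGL(E)$. One-dimensional representations are Weil representations, and so are tensor products of Weil representations.

\begin{lemma}\label{l:gap}
Let $H_1\subset H$ be full subgroups of index $e^{O(n)}$, and let $\kappa$ be attached to $H$ by Theorem~\ref{t:index}. Then $H_1\cap S(\kappa)'$ either equals $S(\kappa)'$ or has index at least $2^{n-O(1)}$ in it.
\end{lemma}

\begin{proof}
Let $\kappa_1\in Q_1^n$ be attached to $H_1$. The group $S(\kappa_1)'$ lies in $S[\kappa]$ and has no non-trivial bounded quotient, by Lemma~\ref{l:small}, so it fixes $\kappa$. By Proposition~\ref{p:stab}(2), the $\kappa$-color of a $\kappa_1$-regular arc is a function of its $\kappa_1$-color. Considering regular frames of length two, we see that this function is a homomorphism $Q_1\to Q$, and it takes $\kappa_1$ to $\kappa$. If it is bijective, we are done. Otherwise all its fibers have at least two elements. By Proposition~\ref{p:stab}(1) and (2), the $S(\kappa)'$-orbit of $\kappa_1$ then has at least $2^{n-O(1)}$ elements, whereas $H_1\subset S[\kappa_1]$.
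\end{proof}

Let $L$ be a non-abelian finite simple group, and $m(L)$ the least index of a proper subgroup. We use the following consequences of the classification and the bounds of \cite{LS}; see \cite[Chapter 5]{KL}. The group $\Out(L)$ is solvable. If $L$ has a non-trivial projective representation of degree $e$, then $m(L)$ and $|\Out(L)|$ are at most $e^{O(1)}$. If moreover $L$ is of Lie type and of bounded rank, then $|L|\le e^{O(1)}$.

\begin{lemma}\label{l:simple}
Suppose $m(L)\ge2^{n-O(1)}$, and $U$ is a non-trivial irreducible projective representation of $L$ of degree at most $c^n$. Then some subgroup of index $e^{O(n)}$ acts on a non-zero subspace of $U$ by a Weil representation.
\end{lemma}

\begin{proof}
If $L=A_m$, then $\dim U\le m^{O(1)}$. So $U$ is not a spin representation, and by \cite{Ra} its partition has a row or column of length $m-O(1)$. Hence $A_{m-O(1)}$ fixes a line. If $L$ has bounded rank, take the trivial subgroup.

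Otherwise $U$ is a projective representation of a perfect classical matrix group $Y$ of large dimension $d$ over $\F_q$, with $d\log q$ comparable to $n$. If $Y$ is symplectic and $q$ is even, replace it by $\Omega_d^+(q)$, which has index $q^{O(d)}$, and $U$ by an irreducible constituent. We show that if $\dim U>1$, then $Y$ has a subgroup $Y_2$ of the same kind, of dimension at least $d-4$ and index $q^{O(d)}$, such that $U|_{Y_2}$ contains $E\otimes U'$, with $E$ a Weil representation and $\dim U'\le q^{-d/3}\dim U$. The lemma follows after boundedly many repetitions.

Let $R$ be the unipotent radical of the stabilizer of a singular line, and $Y_1$ the derived group of a Levi factor. There is a subgroup $Z\subset R$, central in $RY_1$, such that $R/Z$ is a natural $Y_1$-module. Either $Z=1$, or $R$ is a Heisenberg group with center $Z$. The Schur multiplier of $Y$ has order prime to $q$, so $R$ acts linearly on $U$. Let $\theta$ be a non-trivial irreducible constituent. If $\theta$ is trivial on $Z$, it is a character of $R/Z$. Its $Y_1$-orbit has at least $q^{d/3}$ elements and its stabilizer contains a suitable $Y_2$, so we take $U'$ to be its eigenspace. Otherwise $\theta$ has degree $|R/Z|^{1/2}$ and is determined by its central character. Then $Y_2=Y_1$ acts on the $\theta$-isotypic part as $E\otimes U'$, where $E$ is the space of $\theta$.
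\end{proof}

\begin{lemma}\label{l:wreath}
Let a group act on a disjoint union of non-empty sets $\Delta_1,\ldots,\Delta_n$ of bounded size, permuting them through a group containing $A_n$. Then the stabilizer of some point of $\prod\Delta_i$ still induces at least $A_n$.
\end{lemma}

\begin{proof}
Let $p$ be a bounded odd prime greater than $|\Delta_i|$. By taking powers, we can lift any $p$-cycle to an element which acts with order $p$ and is trivial on the sets it does not move. Let $u$ be such a lift of $(1\,2\cdots p)$. For $j>p$, let $y_j$ be such a lift of a cycle taking $1$ to $j$ and fixing $2,\ldots,p$. Choose $s_1\in\Delta_1$, and put $s_i=s_1u^{i-1}$ for $i\le p$ and $s_j=s_1y_j$ for $j>p$. The commutator $u^{-1}y_j^{-1}uy_j$ permutes $s_1,s_j,s_2$ cyclically and is trivial on the other sets. These commutators and $u$ fix $(s_i)$ and induce $A_n$.
\end{proof}

\begin{thm}\label{t:main}
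For every $c$ there are constants $C$ and $N$ with the following property. Let $n\ge N$, and let $\rho$ be a linear or projective representation of $B_n$ of degree at most $c^n$ which has finite image and is irreducible on $P_n$. Then there exist
\begin{enumerate}
\item a connected rack $Q$, a $Q$-module $A$ with $|A|\le C$, and a generating tuple $\kappa\in Q^n$;
\item a subgroup $H$ of index at most $C^n$ in $B_n$, with $S(\kappa)'\subset H\subset S(\kappa)$;
\item a Weil representation $E$ of $H$ whose phase space, as an $S(\kappa)'$-module, is a subquotient of $A^\kappa$;
\end{enumerate}
such that $\rho|_H$ contains $E$. In particular, if $\rho$ is linear, it is a constituent of $\mathrm{Ind}_H^{B_n}E$.
\end{thm}

\begin{proof}
Choose a system of imprimitivity with blocks of least dimension, and let $H_0$ be the stabilizer of a block $U$. Then $H_0$ has index at most $c^n$ and acts primitively on $U$. Since $P_n$ is irreducible, $H_0$ maps onto $S_n$ and $H_0\cap P_n$ is irreducible on $U$. Let $\kappa_0$ be attached to $H_0$ by Theorem~\ref{t:index}, and put $S_0=S(\kappa_0)$. The subgroups $S_0'$ and $H_0\cap S_0$ are normal in $H_0$ and move strands, so they are full. The second has bounded index in $H_0$.

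Write $U$ as a tensor product of as many projective representations $U_i$ of $H_0$, of degree greater than one, as possible. Let $X_i\subset\PGL(U_i)$ be the image of $H_0$. Each $U_i$ is primitive and tensor indecomposable, so by Clifford theory every non-trivial normal subgroup of $X_i$ is irreducible. If $X_i$ has an abelian minimal normal subgroup, then $U_i$ is a Weil representation. Otherwise
$$L^k\subset X_i\subset\Aut(L)\wr S_k$$
for a non-abelian simple group $L$. In this case $U_i$ is a tensor product of $k$ irreducible projective representations of $L$, which $H_0$ permutes transitively. We call them the \emph{slots} of $U_i$. The stabilizer of a slot has index $k=O(n)$ in $H_0$, so it is either full or fixes a strand \cite[\S5.2]{DM}.

Consider first the $U_i$ for which it is full. By Lemma~\ref{l:gap}, $S_0'$ fixes every slot. Being perfect, it maps into $L^k$. The kernel $N_i$ of $H_0\to X_i$ is full. For otherwise it lies in $P_n$, and the map to $S_n$ factors through $X_i$. As $H_0\cap P_n$ is irreducible, this map kills $L^k$, which is impossible since $S_0'$ is full.

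The image of $S_0'$ is either trivial or $L^k$. If it is trivial, then $H_0\cap S_0$ has abelian normal image and so acts trivially; we choose any line in $U_i$. Suppose it is $L^k$. The group $X_i/L^k\subset\Out(L)\wr S_k$ has an abelian subgroup of bounded index, so its order is $O((2|\Out(L)|)^k)=e^{O(n)}$. Apply Lemma~\ref{l:gap} to the inverse image of $L_0\times L^{k-1}$, where $L_0$ has index $m(L)$. It gives $m(L)\ge2^{n-O(1)}$. There are therefore only boundedly many slots of this kind, and Lemma~\ref{l:simple} applies to each.

Let $H_1$ be the subgroup of $H_0\cap S_0$ mapping into the products of the subgroups so obtained. It has index $e^{O(n)}$, and each $U_i$ just considered contains a Weil representation of $H_1$. It contains the intersection of $H_0\cap S_0$ with the $N_i$. An intersection of two full normal subgroups contains their commutator, so $H_1$ is full.

The slots of the remaining non-Weil factors map equivariantly to the strands. The product of their dimensions is at most $c^n$. So there are boundedly many over each strand, they have bounded dimension, and the groups $L$ have bounded order. Each slot therefore contains a bounded non-empty set of lines, the union of these sets being $H_0$-invariant. Let $\Delta_j$ be the set of ways to choose one such line in every slot over the $j$th strand. By Lemma~\ref{l:wreath}, a full subgroup $H_2\subset H_1$ of index $e^{O(n)}$ fixes a point of $\prod\Delta_j$, and hence a line in the tensor product of these factors. Altogether, $U$ contains a Weil representation $E_2$ of $H_2$.

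Let $Q$ and $\kappa$ be attached to $H_2$, put $S=S(\kappa)$, and replace $H_2$ by $H_2\cap S$. Let $V$ be the phase space. The orthogonal complement of $V^{S'}$ is $[V,S']$, so $V_0=V^{S'}\cap[V,S']$ is isotropic. Since $S'$ is perfect, it centralizes the inverse image of $V^{S'}$ in $\mathrm{GL}(E_2)$. Pass to an eigenspace of the inverse image of $V_0$, and to its stabilizer, which contains $S'$ and has index at most $c^n$. This eigenspace is a tensor product $E'\otimes E''$ of Weil representations with phase spaces $V^{S'}/V_0$ and $V_1=[V,S']/V_0$. The projective action on $E'$ is trivial on $S'$, so it is the action of a finite abelian group. It is therefore monomial, and a subgroup $H\supset S'$ of index at most $\dim E'$ fixes a line. Let $E$ be the tensor product of this line with $E''$.

As $S'$ is perfect, $V_1$ has no non-zero trivial submodule or quotient. Its order is at most $c^{2n}$. By Lemma~\ref{l:small}, each non-zero primary part has dimension at least $n/50$, so the primes involved are bounded. Apply Theorem~\ref{t:linear} to each primary part, and let $A$ be the direct sum of the resulting $Q$-modules.
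\end{proof}

Conversely, for any data as in (1)--(3) with $E$ linear, $\mathrm{Ind}_H^{B_n}E$ has degree at most $C^{3n/2}$. Its image is finite as soon as $\det E$ has finite order. The representations of \cite{GJ} correspond to the case in which $Q$ is a point, and Hurwitz permutation representations to the case in which $E$ is trivial.

\section{An Application}

The order of a braid generator in a finite quotient of $B_n$ can be arbitrarily large, even modulo the center. In the setting of Theorem~\ref{t:main} it cannot. We use the theorem of Landesman and Levy \cite{LL} on the stable homology of Hurwitz spaces, in the following special case: if $Q$ is a finite connected rack and $m$ is sufficiently large, then $H_1(S(a),\Q)\to H_1(B_m,\Q)$ is an isomorphism for every generating tuple $a\in Q^m$.

\begin{thm}\label{t:order}
For every $c$ there is a positive integer $N$ with the following property. If $n\ge N$, and $\rho$ is a linear representation of $B_n$ of degree at most $c^n$ which has finite image and is irreducible on $P_n$, then $\rho(\sigma_1)^N$ is scalar.
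\end{thm}

\begin{proof}
Take $Q$, $A$, $\kappa$ and $E$ from Theorem~\ref{t:main}, and let $m$ be large but bounded. Every frame $y$ of length $4$ lies in a frame $u$ of length $m$ whose colors generate $Q$. Let $g\in B(y)$ correspond to $\sigma_1\sigma_3^{-1}$. It has exponent sum zero, so by the result just quoted a bounded power of $g$ lies in $S(u)'$.

In a basis extending $u$, the group $S(u)'$ changes only $m$ coordinates of $A^\kappa$. It therefore acts on the phase space through a group of bounded order. Its image in $\PGL(E)$ thus has an abelian subgroup of bounded index and bounded exponent, and so has a Schur multiplier of bounded exponent. As $S(u)'$ is perfect, its image in $\mathrm{GL}(E)$ has bounded exponent too.

Hence, for some bounded $N$, every conjugate of $(\sigma_1\sigma_3^{-1})^N$ acts trivially on $E$. The translates of $E$ span the space of $\rho$, so $\rho(\sigma_1)^N=\rho(\sigma_3)^N$. Conjugating, $\rho(\sigma_1)^N=\rho(\sigma_4)^N$. This element commutes with every $\rho(\sigma_i)$ and is therefore scalar.
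\end{proof}

\end{document}
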